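\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{princ}[thm]{Principle}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\N{\mathbb{N}}
\def\LL{\mathcal{L}}
\def\ACA{\mathsf{ACA}_0}
\def\ATR{\mathsf{ATR}_0}
\def\ZFC{\mathsf{ZFC}}
\def\ZZ{\mathsf{Z}_2}
\newcommand{\CA}[1]{\Pi^1_{#1}\textup{-}\mathsf{CA}_0}
\def\MI{\Pi^1_2\textup{-}\mathsf{MI}_0}
\def\TR{\Pi^1_2\textup{-}\mathsf{TR}_0}
\def\CB{\mathsf{CB}}
\def\CBL{\mathsf{CBL}}
\def\SC{\mathsf{SC}}
\def\NC{\mathsf{NC}}
\def\MF{\mathrm{MF}}
\def\asa{\leftrightarrow}

\begin{document}
\title[Theorems due to Cantor, Bendixson, and Lindel\"of]{On the strength of theorems due to Cantor, Bendixson, and Lindel\"of}
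\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Reverse Mathematics, Cantor-Bendixson theorem, countable sets, coanalytic sets, inductive definitions, $\Pi^1_3$-comprehension}
\subjclass[2020]{03B30, 03F35, 03E15, 03D70}

\begin{abstract}
Reverse Mathematics classifies theorems by the set existence axioms to which they are equivalent. For theorems of core mathematics provable in second-order arithmetic, the known equivalences end at $\Pi^1_2$-comprehension, which Mummert and Simpson reached in 2005. We go beyond this level with the Cantor-Bendixson theorem for coanalytic sets or, equivalently, for closed subsets of the spaces used by Mummert and Simpson. The usual form of the theorem is equivalent over $\ACA$ to $\Pi^1_2$-monotone induction, and proves the consistency of $\CA2$. Lindel\"of's form, based on condensation points, is provable in $\CA3$ and has the same $\Pi^1_4$-consequences as that system. Indeed, it holds exactly when every $L(X)$ satisfies $\Pi^1_3$-comprehension. The proofs extend a technique of Normann and Sanders for extracting comprehension from the enumeration of a countable set.
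\end{abstract}

\maketitle

\section{Introduction}
\subsection{Motivation and caveat}\label{motiv}
Second-order arithmetic $\ZZ$ is the union of the systems $\CA{k}$, yet almost all of Reverse Mathematics (abbreviated RM; see \cite{Sim}) takes place at or below $\CA1$. How far up classical theorems really go is therefore a basic problem for the program. In 2005, Mummert and Simpson gave the first theorem of core mathematics that is provable in $\ZZ$ and implies $\CA2$. They showed, over $\CA1$, that $\CA2$ is equivalent to a complete metrisation theorem for spaces of maximal filters (\cite{MS}). To the best of our knowledge, the following questions have remained open since.
\begin{enumerate}
\item[(Q0)] Is some classical theorem, expressible and provable in $\ZZ$, equivalent to a set existence axiom strictly stronger than $\CA2$?
\item[(Q1)] Does such a theorem attain the strength of $\CA3$?
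\end{enumerate}

Several known results lie higher, but they are of a different kind. Determinacy for finite differences of $\Pi^0_3$-sets requires arbitrarily large fragments of $\ZZ$, but does not even imply $\Delta^1_2$-comprehension (\cite{MoSh}). The perfect set property for closed subsets of spaces of maximal filters is equivalent to the countability of every $\aleph_1^{L(X)}$ (\cite{Mum}), and hence is not provable in $\ZFC$. There are topological statements that imply all of $\ZZ$ (\cite{Hun}), but these are phrased in higher-order arithmetic.

\smallskip

We answer (Q0) and (Q1) in the affirmative, using two textbook forms of the Cantor-Bendixson theorem.

\smallskip

Two caveats are in order. First, one trivially obtains high levels of comprehension by stating a theorem for projective sets of a high level. We only use \emph{coanalytic} sets. These have the same complexity as the spaces in \cite{MS}, and $\CA2$ already provides their closures and dense sequences. Secondly, our answer to (Q1) is exact as regards consistency strength and $\Pi^1_4$-consequences, and is an equivalence with $\CA3$ under $V=L$. It is not an outright equivalence, and Theorem~\ref{sharp} shows that it cannot be made into one.

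\subsection{From isolated points to condensation points}\label{over}
We now describe our results. All definitions are in Section~\ref{prelim}.

\smallskip

First of all, every second-countable space splits into a countable open part and a closed part without isolated points. Lindel\"of's proof (\cite{Lin}) gives more, as the closed part can be taken to consist of condensation points. We study both statements.

\begin{princ}[$\CB$]
For coanalytic $A\subseteq\N^\N$, there is an open set $U$ such that $A\cap U$ is enumerable and $A\setminus U$ has no isolated points.
\end{princ}

\begin{princ}[$\CBL$]
For coanalytic $A\subseteq\N^\N$, there is an open set $U$ such that $A\cap U$ is enumerable and every point of $A\setminus U$ is a condensation point of $A$.
\end{princ}

The Cantor-Bendixson theorem is equivalent to $\CA1$ for closed sets (\cite[VI.1]{Sim}), and so is its analogue for regular countable spaces (\cite{Gen}). We also consider two variations which do not ask for the code of an open set.

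\begin{princ}[$\SC$]
Every scattered coanalytic set is enumerable.
\end{princ}

\begin{princ}[$\NC$]
For coanalytic $A$, the points of $A$ that are not condensation points of $A$ form an enumerable set.
\end{princ}

Secondly, in answer to (Q0), we prove over $\ACA$ in Section~\ref{scat} that
\begin{equation}\label{EQ}\tag{\textsf{EQ}}
\CB\asa[\CA1+\SC]\asa\MI.
\end{equation}
Here, $\MI$ is the system of monotone $\Pi^1_2$-inductive definitions, which Hachtman used to calibrate $\Sigma^0_3$-determinacy (\cite{Hach}).

\smallskip

Thirdly, in answer to (Q1), we prove over $\ACA$ in Section~\ref{cond} that
\begin{equation}\label{EQ2}\tag{\textsf{EQ2}}
\CBL\asa[\CA1+\NC]\asa\big[\CA1+(\forall X)(\LL(X)\models\CA3)\big],
\end{equation}
where $\LL(X)$ consists of the reals constructible from $X$. Section~\ref{bigger} draws the consequences for consistency strength. It also transfers our results to the spaces of \cite{MS} and to higher-order RM.

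\smallskip

Finally, our method comes from Normann and Sanders (\cite{NS}), who study the gap between a set being countable and its having an enumeration. They show that enumerating a set without limit points yields $\CA2$ in the presence of the Suslin functional; see also \cite{NSunc}, and \cite{MS} for an earlier use of unique witnesses to reach $\CA2$. They also extract a desired object from a countable, lexicographically ordered set of guesses, each of which carries its own witnesses as a `sequence with information'. We apply this idea to guesses at an entire \emph{transfinite induction}. The set of guesses is no longer discrete. The crux is that it is still \emph{scattered}, and that its last member is the correct guess.

\subsection{Preliminaries and definitions}\label{prelim}
We use the systems and conventions of \cite{Sim}. All formulas may have parameters.

\subsubsection{Sets of reals}
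A \emph{real} is an element of $\N^\N$, and sets of numbers are identified with their characteristic functions. A \emph{coanalytic set} (resp.\ a \emph{$\Sigma^1_2$-set}) is the class of reals defined by a $\Pi^1_1$-formula (resp.\ a $\Sigma^1_2$-formula). By the normal form theorem, the coanalytic sets are those of the form
\begin{equation}\label{nf}
\{f:(\forall h)((f,h)\notin[T])\}
\end{equation}
for a tree $T$, so we can quantify over them. We write $[\sigma]$ for the reals extending the finite sequence $\sigma$. An \emph{open set} is given by a set $U$ of finite sequences, and `$f\in U$' means that $f\in[\sigma]$ for some $\sigma\in U$.

\begin{defi}
Let $B$ be a class of reals.
\begin{itemize}
\item $B$ is \emph{enumerable} if it is contained in (the range of) a sequence of reals, also called a \emph{list}. The list is \emph{exact} if its range equals $B$.
\item $f$ is a \emph{condensation point} of $B$ if $B\cap[\sigma]$ is enumerable for no $\sigma\subset f$.
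\item $B$ is \emph{scattered} if the range of every sequence in $B$ has an isolated point.
\end{itemize}
\end{defi}

For well-orders, $\alpha\le\beta$ means that $\alpha$ embeds into $\beta$. We need the following facts.
\begin{enumerate}
\item[(F1)] (Kond\^o; \cite[VI.2]{Sim}) For each $\Pi^1_1$-formula $\psi(g)$ there is a $\Pi^1_1$-formula $\hat\psi(g)$ such that $\CA1$ proves, for all values of the parameters: $\hat\psi(g)$ implies $\psi(g)$, and if $(\exists g)\psi(g)$, then $(\exists! g)\hat\psi(g)$.
\item[(F2)] (\cite[VII.6]{Sim}) $\CA2$ proves $\Sigma^1_2$-choice. Hence it proves that the $\Sigma^1_2$-formulas are closed under number quantifiers.
\item[(F3)] (\cite[V.2]{Sim}) $\ATR$ proves that well-orders are comparable. Thus, any sequence of well-orders is prewellordered by $\le$ and bounded by its sum.
\item[(F4)] (\cite[V.1.9]{Sim}) $\ACA$ proves that no $\Sigma^1_1$-formula defines the class of well-orders.
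\end{enumerate}

\subsubsection{Inductive definitions}
A \emph{prewellordering} is a relation $W\subseteq\N^2$ which is reflexive, transitive, and connected on its field, and whose strict part is well-founded. We read $(n,m)\in W$ as `$n\le m$' and use the notations $W_{<m}$ and $W_{\le m}$ accordingly. An \emph{initial segment} of $W$ is the field or a set $W_{<m}$. For an initial segment $X$, the \emph{next level} $N_W(X)$ consists of the $W$-least elements of the field outside $X$. It is empty if $X$ is the field.

\smallskip

A formula $\varphi(n,X)$ defines an \emph{operator} $\Gamma(X)=\{n:\varphi(n,X)\}$. A set $X$ is \emph{$\Gamma$-closed} if $\Gamma(X)\subseteq X$, and $\Gamma$ is \emph{monotone} if $X\subseteq Y$ implies $\Gamma(X)\subseteq\Gamma(Y)$.

\begin{defi}
A \emph{run} of $\Gamma$ is a prewellordering $W$ with $W_{\le m}=W_{<m}\cup\Gamma(W_{<m})$ for all $m$ in the field. A run is \emph{complete} if its field is $\Gamma$-closed.
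\end{defi}

Thus, a prewellordering $W$ is a complete run of $\Gamma$ if and only if
\begin{equation}\label{next}
N_W(X)=\Gamma(X)\setminus X\quad\text{for every initial segment $X$ of $W$.}
\end{equation}
As in \cite{Tan,Hach}, the system $\MI$ is $\ACA$ plus the statement that every monotone $\Pi^1_2$-operator has a complete run. Constant operators show that it includes $\CA2$.

\subsubsection{Constructible sets}\label{Lsec}
The hierarchy $L_\alpha(X)$ is developed in \cite[VII.3--4]{Sim}, in a set theory that is conservative over $\ATR$ and in which every set is countable. We use this language freely. Let $\LL_\alpha(X)$ be the set of reals in $L_\alpha(X)$, and let $\LL(X)$ be the union over all $\alpha$, viewed also as an $\omega$-structure. The following are provable in $\CA1$ by \cite[VII.4--6]{Sim}.
\begin{enumerate}
\item[(L1)] Each $\LL_\alpha(X)$ has an exact list. The relation `$\alpha$ is a well-order and $E$ is an exact list of $\LL_\alpha(X)$' is $\Sigma^1_2$, and so $\LL(X)$ is a $\Sigma^1_2$-set.
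\item[(L2)] (Shoenfield) $\LL(X)$ contains $X$ and satisfies $\CA1$, and $\Sigma^1_2$-formulas with parameters in $\LL(X)$ are absolute for $\LL(X)$.
\item[(L3)] For $k=2,3$, if $\CA{k}$ holds, then it holds in $\LL(X)$.
\item[(L4)] If $\LL(X)$ satisfies $\CA3$, then it satisfies strong $\Sigma^1_3$-dependent choice. In particular, it then satisfies, for every $\Sigma^1_3$-formula $\eta$: there is a sequence $(Y_n)_{n\in\N}$ with $(\forall n)[(\exists Y)\eta(n,Y)\to\eta(n,Y_n)]$.
\end{enumerate}

\section{Equivalences for the Cantor-Bendixson theorem}
\subsection{Introduction}
We obtain $\CA2$ from each of our principles in Section~\ref{disc}. We then prove \eqref{EQ} in Section~\ref{scat} and \eqref{EQ2} in Section~\ref{cond}.

\smallskip

The sets that we wish to enumerate are $\Sigma^1_2$. The following counterpart of the sequences with information from \cite{NS} turns them into coanalytic sets.

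\begin{nota}[Points with information]
For $B=\{f:(\exists g)\psi(f,g)\}$ with $\psi\in\Pi^1_1$, put $\hat B=\{f\oplus g:\hat\psi(f,g)\}$, where $\hat\psi$ is as in (F1). Then $\hat B$ is coanalytic, and the projection $f\oplus g\mapsto f$ is a continuous bijection from $\hat B$ to $B$.
\end{nota}

\begin{lem}[$\CA2$]\label{info}
Let $B$ be a $\Sigma^1_2$-set.
\begin{enumerate}
\item[(i)] If $B$ is non-empty, it has a dense sequence. If it is also enumerable, it has an exact list.
\item[(ii)] $B$ is enumerable if and only if $\hat B$ is.
\item[(iii)] If $B$ is scattered, then so is $\hat B$.
\end{enumerate}
\end{lem}
\begin{proof}
For (i), form the set of $\sigma$ with $B\cap[\sigma]\ne\emptyset$ and choose a point for each by (F2). Given a list containing $B$, the set of indices of its terms in $B$ exists, and yields an exact list. For (ii), a list for $\hat B$ projects to a list for $B$, while (F2) attaches the information to each term of an exact list of $B$. For (iii), a continuous injection maps a set without isolated points to a set without isolated points.
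\end{proof}

\subsection{Discrete sets and comprehension}\label{disc}
The second half of the following proof is the argument by unique witnesses mentioned in Section~\ref{over}.

\begin{lem}[$\ACA$]\label{boot}
We have $\CBL\to\CB\to\CA1$. Moreover, over $\CA1$, each of $\CB$, $\SC$, and $\NC$ implies $\CA2$.
\end{lem}
\begin{proof}
Let $A$ and $U$ be as in $\CBL$. If $[\sigma]$ isolates $f$ in $A\setminus U$, then $A\cap[\sigma]\subseteq\{f\}\cup(A\cap U)$ is enumerable. This is impossible, since $f$ is a condensation point. Hence $\CBL\to\CB$.

Next, assume $\CB$ and let $(S_n)_{n\in\N}$ be a sequence of trees. Put $p_n=\langle n,0,0,\dots\rangle$ and apply $\CB$ to
\[
A=\{f: f=p_{f(0)}\text{ or $S_{f(0)}$ is well-founded}\}.
\]
If $S_n$ is ill-founded, then $p_n$ is isolated in $A$, so $p_n\in U$. If $S_n$ is well-founded, then $[\langle n\rangle]\subseteq A$. By diagonalisation, no neighbourhood of $p_n$ is enumerable, so $p_n\notin U$. Thus $\{n:S_n\text{ is well-founded}\}$ exists, and $\CA1$ follows.

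Finally, assume $\CA1$, fix a $\Pi^1_1$-formula $\psi(n,g)$, and put $A=\{\langle n\rangle*g:\hat\psi(n,g)\}$. Every point of $A$ is isolated, so each of the three principles provides a list $(f_k)_{k\in\N}$ containing $A$. The set $K=\{k:f_k\in A\}$ exists, and $(\exists g)\psi(n,g)$ is equivalent to $(\exists k\in K)(f_k(0)=n)$.
\end{proof}

\subsection{Scattered sets and inductive definitions}\label{scat}
In this section, we prove \eqref{EQ}.

\smallskip

First of all, we need to compare prewellorderings $V$ and $W$. Let $V\wedge W$ be the set of $m$ in both fields such that $V_{\le m}=W_{\le m}$ and the two relations agree on this set. This is an initial segment of both, on which they agree. For $X=V\wedge W$, we have
\begin{equation}\label{split}
N_V(X)=N_W(X)\ \to\ \big[N_V(X)=\emptyset\text{ and }V=W\big].
\end{equation}
Indeed, the members of a common next level would belong to $V\wedge W$. Hence both levels are empty, and both fields equal $X$.

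\begin{lem}[$\CA2$]\label{runs}
Every $\Pi^1_1$-operator, monotone or not, has a unique complete run.
\end{lem}
\begin{proof}
Uniqueness follows from \eqref{next} and \eqref{split}. For existence, let $V$ and $W$ be runs of the operator $\Gamma$, and put $X=V\wedge W$. Each of $N_V(X)$ and $N_W(X)$ is empty or equals $\Gamma(X)\setminus X$, so one of them is empty by \eqref{split}. Thus, one of the two runs is an initial part of the other.

Being a run of $\Gamma$ is $\Sigma^1_2$ by (F2), so the union of all runs exists. By the previous paragraph, it is a run. Let $F$ be its field. If $\Gamma(F)\setminus F$ were non-empty, adding it as a top level would give a longer run. Hence the union is complete.
\end{proof}

Secondly, the following is our main technical result.

\begin{thm}[$\CA1+\SC$]\label{key}
Let $\Gamma$ be a $\Pi^1_2$-operator, not necessarily monotone, and let $J$ be a set contained in every $\Gamma$-closed set. Then $\Gamma$ has a run whose field includes $J$.
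\end{thm}
\begin{proof}
We have $\CA2$ by Lemma~\ref{boot}. We define a set of guesses at the run, show that it is scattered, and read off the correct guess from an enumeration.

\smallskip

\emph{The guesses.} The normal form theorem and the Kleene-Brouwer ordering provide linear orders $K(n,X,g)$, uniformly arithmetical in the data, such that
\[
n\notin\Gamma(X)\asa(\exists g)(K(n,X,g)\text{ is a well-order}).
\]
For a well-order $\alpha$, define the $\Pi^1_1$-operator $\Gamma_\alpha$ by
\[
n\in\Gamma_\alpha(X)\asa\big[J\not\subseteq X\text{ and there is no $g$ such that $K(n,X,g)$ embeds into $\alpha$}\big].
\]
Let $W^\alpha$ be its complete run, given by Lemma~\ref{runs}. We have the following properties.
\begin{enumerate}
\item[(A1)] If $\alpha\le\beta$, then $\Gamma_\beta(X)\subseteq\Gamma_\alpha(X)$.
\item[(A2)] If $J\not\subseteq X$, then $\emptyset\ne\Gamma(X)\setminus X\subseteq\Gamma_\alpha(X)\setminus X$ for every $\alpha$.
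\item[(A3)] If $J\not\subseteq X$, then $\Gamma_\alpha(X)=\Gamma(X)$ for all sufficiently long $\alpha$.
\item[(A4)] If $\alpha\le\gamma\le\beta$ and $W^\alpha=W^\beta$, then $W^\gamma=W^\beta$.
\end{enumerate}
Property (A1) is immediate, and (A2) holds because such an $X$ is not $\Gamma$-closed. For (A3), choose a witness $g_n$ for each $n\notin\Gamma(X)$ and take the sum of the well-orders $K(n,X,g_n)$. For (A4), let $X$ be an initial segment of $W^\beta$. Then $\Gamma_\alpha(X)\setminus X=\Gamma_\beta(X)\setminus X$ by \eqref{next}, and this set equals $\Gamma_\gamma(X)\setminus X$ by (A1). Hence $W^\beta$ is the complete run of $\Gamma_\gamma$.

The set of guesses $B=\{W^\alpha:\alpha\text{ is a well-order}\}$ is $\Sigma^1_2$ by (F2).

\smallskip

\emph{The set $B$ is scattered.} Suppose that $D=\{W_k:k\in\N\}\subseteq B$ has no isolated points. We may assume that the $W_k$ are distinct. By (F2), choose well-orders $\alpha_k$ with $W_k=W^{\alpha_k}$. These have distinct lengths by (A1), so comparing them well-orders $D$. Among the non-empty initial segments of $D$ that are open in $D$, one of which is $D$ itself, let $D'$ be the shortest. Then $D'$ has no isolated points, and hence has more than one element.

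Let $W$ be the first element of $D'$. The sets $V\wedge W$ for $V\in D'\setminus\{W\}$ are initial segments of $W$. Fix $V$ for which $X=V\wedge W$ is shortest. Then $X$ is an initial segment of every member of $D'$, so \eqref{next} gives
\begin{equation}\label{levels}
N_{W_k}(X)=\Gamma_{\alpha_k}(X)\setminus X\quad\text{for all $W_k\in D'$.}
\end{equation}
By (A1), these sets decrease along $D'$. By \eqref{split}, there is $n\in N_W(X)\setminus N_V(X)$. In particular, the sets \eqref{levels} are not all empty, so $J\not\subseteq X$. By (A2), some number $m$ belongs to all of them.

In each $W_k\in D'$, the number $m$ thus marks the first level after $X$. Since $n\notin X$, we obtain
\[
(n,m)\in W_k\asa n\in N_{W_k}(X).
\]
The left-hand side is an open condition on $W_k$. The right-hand side defines an initial segment of $D'$ which contains $W$ and omits $V$. This contradicts the choice of $D'$.

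\smallskip

\emph{The last guess.} By $\SC$ and Lemma~\ref{info}, $B$ has an exact list. Using (F2), write it as $(W^{\alpha_k})_{k\in\N}$. Let $\gamma$ be the sum of the $\alpha_k$ and put $W=W^\gamma$. For any $\beta\ge\gamma$, there is $k$ with $W^\beta=W^{\alpha_k}$, so $W^\beta=W$ by (A4).

Now let $m$ be in the field of $W$ and put $X=W_{<m}$. As $N_W(X)\ne\emptyset$, we have $J\not\subseteq X$. By (A3), there is $\beta\ge\gamma$ with $\Gamma_\beta(X)=\Gamma(X)$. Since $W=W^\beta$, it follows that $W_{\le m}=X\cup\Gamma(X)$. Hence $W$ is a run of $\Gamma$. Its field is $\Gamma_\gamma$-closed, and therefore includes $J$ by (A2).
\end{proof}

Thirdly, we can now establish \eqref{EQ}.

\begin{thm}[$\ACA$]\label{mainA}
The following are equivalent.
\begin{enumerate}
\item[(a)] $\CB$.
\item[(b)] $\CA1+\SC$.
\item[(c)] $\MI$.
\end{enumerate}
\end{thm}
\begin{proof}
Each item implies $\CA2$, by Lemma~\ref{boot} in the case of (a) and (b).

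For (a)$\to$(b), let $A$ be scattered and let $U$ be as in $\CB$. If $A\setminus U$ were non-empty, Lemma~\ref{info} would provide a dense sequence in it. The range of this sequence has no isolated points, a contradiction. Hence $A=A\cap U$ is enumerable.

For (b)$\to$(c), let $\Gamma$ be a monotone $\Pi^1_2$-operator. The formula `$X$ is $\Gamma$-closed' reads $(\forall n\notin X)(n\notin\Gamma(X))$, which is $\Sigma^1_2$ by (F2). The intersection $J$ of all $\Gamma$-closed sets is therefore $\Pi^1_2$, and exists. By monotonicity, $J$ is $\Gamma$-closed. Theorem~\ref{key} yields a run $W$ with field $F\supseteq J$. If $m$ were $W$-least in $F\setminus J$, we would have $m\in\Gamma(W_{<m})\subseteq\Gamma(J)\subseteq J$. Hence $F=J$, and $W$ is complete.

For (c)$\to$(a), fix a coanalytic set $A$. For a set $U$ of finite sequences, put
\[
\Gamma(U)=\{\sigma:(A\cap[\sigma])\setminus U\text{ has at most one element}\}.
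\]
This operator is $\Pi^1_2$ and monotone. Let $W$ be a complete run, with field $U$. If $[\sigma]$ isolated a point of $A\setminus U$, then $\sigma\in\Gamma(U)\subseteq U$, which is absurd. Hence $A\setminus U$ has no isolated points.

For $\sigma\in U$, put $A_\sigma=(A\cap[\sigma])\setminus W_{<\sigma}$, where $W_{<\sigma}$ is read as an open set. As $\sigma\in\Gamma(W_{<\sigma})$, the set $A_\sigma$ has at most one element. Each $f\in A\cap U$ belongs to $A_\sigma$, where $\sigma$ is $W$-least among the initial segments of $f$ in $U$. By $\CA2$ and (F2), we can form $\{\sigma\in U:A_\sigma\ne\emptyset\}$ and list the corresponding points. Thus, $A\cap U$ is enumerable.
\end{proof}

\subsection{Condensation points and constructible sets}\label{cond}
In this section, we prove \eqref{EQ2}. The reversal expresses $\Sigma^1_3$-statements about $\LL(X)$ in terms of the enumerability of coanalytic sets. A related link between bounded coanalytic sets and definability over $L$ is familiar from descriptive set theory; see \cite{KMS}.

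\smallskip

First of all, we distinguish two cases according to the size of $\LL(X)$.

\begin{lem}[$\CA2$]\label{cases}
If $\LL(X)$ is enumerable, then it satisfies full comprehension. Otherwise, every enumerable $\Sigma^1_2$-subset of $\LL(X)$ is contained in a list that belongs to $\LL(X)$.
\end{lem}
\begin{proof}
An enumerable $\Sigma^1_2$-set $B\subseteq\LL(X)$ is contained in some $\LL_\gamma(X)$. Indeed, take an exact list of $B$, choose a level for each term by (L1) and (F2), and sum these levels.

If $\LL(X)$ is enumerable, it therefore equals $\LL_\gamma(X)$ for all large $\gamma$. A set of numbers definable over $\LL(X)$ is then definable over $L_\gamma(X)$, and so belongs to $\LL(X)$.

Otherwise, given $B\subseteq\LL_\gamma(X)$, there is $f\in\LL(X)\setminus\LL_\gamma(X)$. By (L1) and (L2), $\LL(X)$ contains a well-order $\delta$ and an exact list of $\LL_\delta(X)$ in which $f$ occurs. Then $\gamma\le\delta$, so this list contains $B$.
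\end{proof}

Secondly, we need a consequence of the Mansfield-Solovay theorem (\cite{Man,Sol}). The proof is the classical one, which we include to show that $\CA2$ suffices.

\begin{lem}[$\CA2$]\label{mans}
If the set $A$ in \eqref{nf} is enumerable and $T$ is recursive in $X$, then $A\subseteq\LL(X)$.
\end{lem}
\begin{proof}
We may assume that $A$ has an exact list. For $f\in A$, the tree $T^f=\{\tau:(\overline f|\tau|,\tau)\in T\}$ is well-founded. Let $\alpha>0$ be an ordinal bounding the Kleene-Brouwer orderings of these trees. List all finite sequences as $(\tau_i)_{i\in\N}$ with $|\tau_i|\le i$. Let $S$ be the tree of pairs $(s,r)\in\N^k\times\alpha^k$, for $k\in\N$, such that
\[
\text{$r(j)<r(i)$ whenever $i,j<k$, $\tau_i\subsetneq\tau_j$, and $(\overline s|\tau_j|,\tau_j)\in T$.}
\]
Then $A$ is the projection of $[S]$, and $S\in L_\delta(X)$ for some limit ordinal $\delta$.

Say that two nodes \emph{split} if their first coordinates are incompatible. By recursion, let $S_\xi$ be the set of nodes of $S$ that have two splitting extensions in $S_{<\xi}=S\cap\bigcap_{\eta<\xi}S_\eta$. Given a code for $\alpha$, this recursion is arithmetical.

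We claim that some $S_\beta$ is empty. Otherwise, (F4) yields such a hierarchy of non-empty sets along a linear order with a descending sequence $j_0>j_1>\cdots$. Each node of $S_{j_k}$ has two splitting extensions in $S_{j_{k+1}}$. One of these has a first coordinate incompatible with the $k$-th term of the list of $A$. Choosing it at each step gives a branch of $S$ whose projection is not in the list, a contradiction.

Next, $H_\xi=\{(\eta,u):\eta<\xi\text{ and } u\in S_\eta\}$ belongs to $L_{\delta+\omega\cdot(\xi+1)}(X)$ for all $\xi\le\beta$. This follows by induction, which is available because both hierarchies exist as sets. At successors, $H_{\xi+1}$ is obtained from $H_\xi$, $S$, and $\xi$ by rudimentary operations. At a limit $\xi$, the set $H_\xi=\bigcup_{\eta<\xi}H_\eta$ is definable over $L_{\delta+\omega\cdot\xi}(X)$, since `$H=H_\eta$' is a $\Delta_0$-condition on $H$, $S$, and $\eta$. Hence each $S_{<\xi}$ with $\xi\le\beta$ is constructible from $X$.

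Finally, let $f\in A$ be the projection of a branch $b$ of $S$. Let $\xi\le\beta$ be least such that some node $u$ of $b$ is not in $S_\xi$. All nodes of $b$ lie in $S_{<\xi}$, and no two extensions of $u$ in $S_{<\xi}$ split. Thus, $f$ is the union of the first coordinates of these extensions, and $f\in\LL(X)$.
\end{proof}

Thirdly, we establish \eqref{EQ2}.

\begin{thm}[$\ACA$]\label{mainB}
The following are equivalent.
\begin{enumerate}
\item[(a)] $\CBL$.
\item[(b)] $\CA1+\NC$.
\item[(c)] $\CA1$ holds, and $\LL(X)$ satisfies $\CA3$ for every $X$.
\end{enumerate}
\end{thm}
\begin{proof}
Each item implies $\CA2$, by Lemma~\ref{boot} for (a) and (b), and by (L2) for (c).

The implication (a)$\to$(b) is immediate. For (b)$\to$(a), let the list $E$ be as in $\NC$, and let $U$ be the set of $\sigma$ such that $E$ contains $A\cap[\sigma]$. This set exists by $\CA2$, and $A\cap U$ is enumerable. If $A\cap[\sigma]$ is enumerable, then none of its points is a condensation point, so $\sigma\in U$. Hence all points of $A\setminus U$ are condensation points of $A$.

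\smallskip

For (b)$\to$(c), fix $X$. By Lemma~\ref{cases}, we may assume that $\LL(X)$ is not enumerable. Let $\chi(n,Y)$ be a $\Pi^1_2$-formula with parameters in $\LL(X)$. Call $n$ \emph{good} if $\chi(n,Y)$ holds for some $Y\in\LL(X)$. By (L2), it suffices to show that the good numbers form a set in $\LL(X)$. Define
\[
B_n=\big\{f:\text{for some $\alpha$, $f\in\LL_\alpha(X)$ and $(\forall Y\in\LL_\alpha(X))\neg\chi(n,Y)$}\big\}.
\]
By (L1), the quantifier over $\LL_\alpha(X)$ amounts to a number quantifier. Hence $B_n$ is $\Sigma^1_2$, uniformly in $n$.

If $n$ is not good, then $B_n=\LL(X)$. If $n$ is good, with a witness in $\LL_\beta(X)$, then $B_n\subseteq\LL_\beta(X)$. In this case $B_n$ is enumerable, and so is $\hat B_n$ by Lemma~\ref{info}.

Now apply $\NC$ to the coanalytic set $A=\{\langle n\rangle*h:h\in\hat B_n\}$. For good $n$, the set $A\cap[\langle n\rangle]$ is enumerable, so it contains no condensation point of $A$. Projecting the list provided by $\NC$, we obtain a single list that contains $B_n$ for every good $n$. Since $\LL(X)$ is not enumerable, some $f\in\LL(X)$ is not in this list. Then, for all $n$,
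\[
n\text{ is good}\asa f\notin B_n.
\]
The right-hand side is $\Pi^1_2$ with parameters in $\LL(X)$. It defines a set in $\LL(X)$ by (L2) and (L3).

\smallskip

For (c)$\to$(b), let $A$ be coanalytic with parameter $X$. Call $\sigma$ \emph{small} if $A\cap[\sigma]$ is enumerable. We need one list that contains $A\cap[\sigma]$ for all small $\sigma$. These sets are contained in $\LL(X)$ by Lemma~\ref{mans}, so we are done if $\LL(X)$ is enumerable.

Otherwise, by Lemma~\ref{cases}, each small $\sigma$ has a list $E\in\LL(X)$ containing $A\cap[\sigma]$. The relation `$E$ contains $A\cap[\sigma]$' is $\Pi^1_2$, hence absolute by (L2). By (L4), there is a sequence $(E_\sigma)$ such that $E_\sigma$ contains $A\cap[\sigma]$ for every small $\sigma$. Merging these lists yields $\NC$.
\end{proof}

\section{The bigger picture}\label{bigger}
We locate $\CB$ and $\CBL$ in the hierarchy of consistency strength (Section~\ref{strength}) and show that \eqref{EQ2} is optimal (Section~\ref{limit}). We then restate our results in the frameworks of \cite{MS} and \cite{NS} (Section~\ref{frame}).

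\subsection{Consistency strength}\label{strength}
First of all, the following corollary completes our answer to (Q0). The system $\TR$ is defined like $\ATR$, but with $\Pi^1_2$-formulas.

\begin{cor}\label{TRcor}
The system $\ACA+\CB$ proves $\TR$ and the consistency of $\CA2$.
\end{cor}
\begin{proof}
Fix a well-order $\alpha$ and a $\Pi^1_2$-formula $\varphi(n,Y)$. Put $J=\alpha\times\{0\}$, and let $\Gamma(X)=\emptyset$ if $J\subseteq X$. Otherwise, let $j$ be $\alpha$-least with $(j,0)\notin X$, and put
\[
\Gamma(X)=\{(j,0)\}\cup\big\{(j,n+1):\varphi\big(n,\{(i,m):i<_\alpha j\text{ and }(i,m+1)\in X\}\big)\big\}.
\]
Every $\Gamma$-closed set includes $J$. By Theorems~\ref{mainA} and~\ref{key}, $\Gamma$ has a run with field $F\supseteq J$. In this run, the pairs $(j,0)$ enter in the order of $\alpha$, and the $j$-th column of $F$ enters together with $(j,0)$. Hence $\{(j,n):(j,n+1)\in F\}$ is the result of iterating $\varphi$ along $\alpha$.

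In particular, there is a sequence $(Y_k)_{k\in\N}$ in which $Y_{k+1}$ is the complete $\Pi^1_2$-set relative to $Y_k$. By (F1), a true $\Sigma^1_2$-statement about $Y_k$ has a witness recursive in $Y_{k+1}$. The sets recursive in some $Y_k$ thus form a countable coded $\omega$-model which is correct for $\Sigma^1_2$-formulas. This model satisfies $\CA2$.
\end{proof}

Secondly, our answer to (Q1) is as follows.

\begin{cor}\label{cons}~
\begin{enumerate}
\item[(i)] $\CA3$ proves $\CBL$, and hence $\CB$.
\item[(ii)] $\ACA+\CBL$ and $\CA3$ prove the same $\Pi^1_4$-sentences.
\item[(iii)] Over $\CA1+(\exists X)(\forall f)(f\in\LL(X))$, we have $\CBL\asa\CA3$.
\item[(iv)] $\ACA+\CBL$ proves the consistency of $\ACA+\CB$.
\end{enumerate}
\end{cor}
\begin{proof}
Items (i) and (iii) follow from Theorem~\ref{mainB} and (L3). For (ii), suppose that $\CA3$ proves $(\forall X)(\exists Y)\chi(X,Y)$ with $\chi\in\Pi^1_2$. Assuming $\CBL$, this sentence holds in each $\LL(X)$. Hence it is true, by (L2).

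For (iv), argue in $\LL(\emptyset)$, which has the same arithmetical truths as the universe. By Theorem~\ref{mainB}, (L4), and (i), we have $\CB$ and strong $\Sigma^1_3$-dependent choice. The latter provides a countable coded $\omega$-model $M$ of $\ACA$ which is correct for $\Sigma^1_3$-formulas (\cite[VII.7]{Sim}). Let $A$ be coanalytic with parameters in $M$. The following $\Sigma^1_3$-statement is true: there are $U$, a list containing $A\cap U$, and a sequence which supplies two distinct points of $(A\cap[\sigma])\setminus U$ for each $\sigma$ such that this set is non-empty. It therefore holds in $M$, and so $M$ satisfies $\CB$.
\end{proof}

\begin{rem}[Determinacy]
Hachtman shows over $\CA1$ that $\Sigma^0_3$-determinacy holds if and only if every set belongs to a countable coded $\beta$-model of $\MI$ (\cite{Hach}). By Theorem~\ref{mainA}, $\Sigma^0_3$-determinacy thus says that every set belongs to a countable coded $\beta$-model of the Cantor-Bendixson theorem for coanalytic sets.
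\end{rem}

\subsection{The limits of the reversal}\label{limit}
The reference to $\LL(X)$ in \eqref{EQ2} cannot be removed.

\begin{thm}\label{sharp}
If $\ZFC$ is consistent, then $\ACA+\CBL$ does not prove $\Sigma^1_3$-induction. In particular, it does not prove $\CA3$.
\end{thm}
\begin{proof}
Let $N_0$ be a countable model of $\ZFC+V=L$ with nonstandard natural numbers. For standard $k$, obtain $N_{k+1}$ from $N_k$ by collapsing $\omega_1$ with finite conditions. Let $M$ consist of the natural numbers of $N_0$ and the reals of all the $N_k$.

By Shoenfield's theorem, $\Sigma^1_2$-formulas are absolute between the $N_k$, and hence between each $N_k$ and $M$. Thus, $M$ satisfies $\CA2$. Moreover, for $X\in N_k$, the class $\LL(X)$ of $M$ consists of the reals of $L[X]^{N_k}$, and so satisfies $\CA3$. By Theorem~\ref{mainB}, $M$ satisfies $\CBL$.

The statement that a well-order has the length of a cardinal of $L$ is $\Pi^1_2$. Indeed, by condensation, it says that no countable level of $L$ contains a bijection between this length and a smaller ordinal. Let $\theta(n)$ be the $\Sigma^1_3$-formula stating that there are $n$ infinite well-orders of this kind with distinct lengths. It holds in $M$ if and only if it holds in some $N_k$, and it holds in $N_k$ if and only if $n\le k+1$. Hence $\theta$ defines the standard numbers in $M$.
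\end{proof}

\subsection{Other frameworks}\label{frame}
First of all, we consider the spaces of \cite{MS,Mum}. For a countable poset $P$, the space $\MF(P)$ consists of the maximal filters on $P$, with basic open sets $N_p=\{x:p\in x\}$. Open sets are coded by subsets of $P$, and closed sets are their complements. Let $\CB_{\MF}$ and $\CBL_{\MF}$ be our two principles, stated for closed subsets of these spaces.

\begin{cor}[$\ACA$]
We have $\CB_{\MF}\asa\CB$ and $\CBL_{\MF}\asa\CBL$.
\end{cor}
\begin{proof}
A closed subset of $\MF(P)$ is a coanalytic set of reals, and `$x\in N_p$' is arithmetical. The proofs of (c)$\to$(a) in Theorem~\ref{mainA} and of (c)$\to$(b)$\to$(a) in Theorem~\ref{mainB} therefore apply with $N_p$ in place of $[\sigma]$. This gives the reverse implications.

For the forward implications, we use the construction from \cite{MS}. Let $A$ be as in \eqref{nf}. Let $P$ consist of all finite sequences $\sigma$ and all pairs $(\sigma,\tau)\in T$. Within each of the two kinds, extensions lie lower. In addition, put $(\sigma',\tau)\le\sigma$ whenever $\sigma\subseteq\sigma'$. Let $C$ be the closed set of maximal filters that contain no pair.

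Each member of $C$ has the form $x_f=\{\overline fk:k\in\N\}$. A filter properly extending $x_f$ contains pairs of every length, and these form a branch $(f,h)$ of $T$. Conversely, any such branch yields a proper extension of $x_f$. Hence $C=\{x_f:f\in A\}$. Since $x_f\in N_\sigma$ if and only if $f\in[\sigma]$, a decomposition of $C$ yields one of $A$.
\end{proof}

Secondly, we return to the higher-order setting of \cite{NS}, where a set of reals is given by an arbitrary characteristic function. The system $\CA1^\omega$, based on the Suslin functional, is $\Pi^1_3$-conservative over $\CA1$ (\cite{SY}). Normann and Sanders raise it to $\CA2$ by enumerating sets without limit points. Scattered sets and condensation points raise it further.

\begin{cor}[$\CA1^\omega$]
If every scattered subset of $\N^\N$ is enumerable, then $\MI$ holds. If, for every $A\subseteq\N^\N$, the points of $A$ that are not condensation points form an enumerable set, then all $\Pi^1_4$-consequences of $\CA3$ hold.
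\end{cor}
\begin{proof}
The Suslin functional provides a characteristic function for every coanalytic set. The two hypotheses therefore imply $\SC$ and $\NC$, respectively. Now apply Theorems~\ref{mainA} and~\ref{mainB} and Corollary~\ref{cons}.
\end{proof}

\end{document}
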